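\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OD}{\mathcal{O}_D}
\newcommand{\ud}{\mathcal{U}_d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Averages of Unlabeled Networks:\\ A Short Proof of Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Averaging networks whose vertices carry no labels leads to a Fr\'echet mean on a quotient space, and such a mean need not be unique. The main theorem of Kolaczyk, Lin, Rosenberg, Walters and Xu asserts uniqueness for distributions supported in an explicit cone. We give an elementary one-page proof. Specifically, we (i) show that relabeling one of two nonzero networks in the closed cone strictly lowers their inner product, (ii) deduce, by expanding a square, that the ordinary expectation gives the only minimizer of the Fr\'echet function on the whole space, and (iii) obtain the central limit theorem for network averages from the classical one. A finite second moment replaces the original assumptions of compactness and convexity.
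\end{abstract}

\noindent\emph{MSC subject classifications:} Primary 62E20, 62G20; secondary 53C20.

\noindent\emph{Keywords:} Fr\'echet mean, graphs, quotient space.

\section{Introduction}

In studies of brain connectivity or of personal social ties, each observation is often an entire network. The first summary one wants of such data is an average. For networks on a common labeled vertex set, the average can be taken edge by edge, and tests can be built on it \cite{Ginestet}. Without labels, a network is known only up to a permutation of its vertices. The data then lie in a quotient space (see, e.g., \cite{CFV}), and an average is defined as a minimizer of the mean squared distance, that is, as a Fr\'echet mean. There may be several minimizers, whereas the usual limit theorems require exactly one.

Kolaczyk, Lin, Rosenberg, Walters and Xu \cite{KLRWX} gave a sufficient condition for uniqueness. Fix a labeled network $w$ with no symmetries, and let $a$ be the least angle between $w$ and its other labelings. Their main result \cite[Thm.~4.5]{KLRWX} states that a distribution on a compact convex set of networks within angle $a/4$ of $w$ has a unique Fr\'echet mean, represented by its center of mass. This region is larger than the one they derive from the general Riemannian bound of Afsari \cite{Afsari}. A cone condition of the same type was stated earlier by Jain \cite[\S3.5]{Jain15}, who also treated the analogous question for partitions \cite{Jain16}.

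For finite samples, it is a familiar idea to study the mean by comparing observations in pairs. The idea underlies the equivalence between sample means and multiple alignments \cite[\S3.3]{Jain15}, and Cao and Monod \cite{CM} use strict pairwise comparisons to prove a uniqueness theorem for persistence diagrams. In metric geometry it appears as the Lang--Schroeder--Sturm inequality \cite{LS,Sturm}. The work closest to ours is that of Mixon, Needham and Willey \cite[\S3.2]{MNW}. They show that if the quotient map preserves all distances within a finite sample, then the Euclidean average represents one of its Fr\'echet means.

In this paper we prove the theorem of \cite{KLRWX} from one lemma and one inequality. The non-strict form of the lemma is in \cite{KLRWX}, and the inequality is a form of the pairwise idea. We add two observations. First, relabeling preserves total edge weight, and this makes the lemma strict even on the boundary of the cone. Second, if the observations are grouped by the permutation that best matches them to a candidate mean, then any distribution reduces to finitely many vectors in the cone. Existence, uniqueness and the value of the mean then follow together, with no fundamental domain and no preliminary description of the minimizers. The inequality also excludes candidates outside the given convex set, which the argument in \cite{KLRWX} does not examine.

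Section~\ref{sec:space} fixes notation. Section~\ref{sec:averages} defines network averages and derives their limit theorems from the uniqueness theorem. That theorem is proved in Section~\ref{sec:unique}, where we also compare the proof with earlier ones. Section~\ref{sec:disc} comments on the scope of the argument.

\section{The space of unlabeled networks}\label{sec:space}

Let $d\ge3$ and $D=\binom d2$. We identify a labeled, undirected, weighted network on $d$ vertices with its vector of edge weights in $\OD=[0,\infty)^D$. The symmetric group $\Sigma_d$ relabels the vertices, and so permutes the coordinates of $\R^D$. It therefore preserves both the Euclidean inner product and the \emph{total weight}
\[
s(x)=x_1+\dots+x_D .
\]
The space of unlabeled networks is $\ud=\OD/\Sigma_d$, with quotient map $q(x)=[x]$ and Procrustean distance
\[
d_P([x],[y])=\min_{\sigma\in\Sigma_d}|x-\sigma y| .
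\]

We write $\angle(x,y)$ for the angle between nonzero vectors. On the unit sphere this is the great-circle distance. We use its triangle inequality along with the usual equality case: a path of length $\angle(u,v)<\pi$ from $u$ to $v$ runs along the shortest arc joining them.

\begin{definition}
A vector $w\in\OD$ is \emph{distinct} if $\sigma w\ne w$ for all $\sigma\ne\id$. For such $w$, set
\[
a=\min_{\sigma\ne\id}\angle(w,\sigma w),\qquad
F_{a/4}=\bigl\{x\in\OD:\ \ip{x}{w}\ge |x|\,|w|\cos(a/4)\bigr\}.
\]
\end{definition}

We fix a distinct vector $w$ throughout. Then $0<a\le\pi/2$, and $F_{a/4}$ is the closed convex cone consisting of $0$ and all networks within angle $a/4$ of $w$.

\section{Network averages and their limit theorems}\label{sec:averages}

Let $X$ be a random vector in $\OD$ with $\E|X|^2<\infty$. The \emph{Fr\'echet function} of the random unlabeled network $[X]$ is
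\[
f([p])=\E\, d_P^2([p],[X]),\qquad [p]\in\ud ,
\]
and a \emph{Fr\'echet mean} $\mu$ is a minimizer of $f$ over all of $\ud$. An \emph{empirical Fr\'echet mean} $\mu_n$ of $[X_1],\dots,[X_n]$ is a Fr\'echet mean of their empirical distribution.

We show in Section~\ref{sec:unique} that $q$ is an isometry on $F_{a/4}$; see \eqref{eq:isom}. Let $\phi:q(F_{a/4})\to F_{a/4}$ denote its inverse.

\begin{theorem}\label{thm:clt}
Let $X,X_1,X_2,\dots$ be i.i.d.\ in $F_{a/4}$, with $\E|X|^2<\infty$. Then $\mu$ and every $\mu_n$ are unique and lie in $q(F_{a/4})$. Moreover, $\mu_n\to\mu$ almost surely, and
\[
\sqrt n\,\bigl(\phi(\mu_n)-\phi(\mu)\bigr)\xrightarrow{\ L\ } N\bigl(0,\operatorname{Cov}X\bigr).
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} below to the law of $X$ and to the empirical distribution. This gives uniqueness, with $\phi(\mu)=\E X$ and $\phi(\mu_n)=(X_1+\dots+X_n)/n$. The claims are now the strong law and the central limit theorem in $\R^D$.
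\end{proof}

This contains \cite[Thm.~3.4]{KLRWX}, where the covariance has the form $\Lambda^{-1}C\Lambda^{-1}$. Indeed, the squared distance $|p-X|^2$ has Hessian $\Lambda=2I$, and its gradient has covariance $C=4\operatorname{Cov}X$.

\section{Uniqueness of the Fr\'echet mean}\label{sec:unique}

In \S\ref{sec:proof} we prove the main theorem, using only the definitions above. In \S\ref{sec:compare} we explain which steps of the earlier arguments have been removed, and why the strict inequality in the next lemma is needed.

\subsection{The main result}\label{sec:proof}

\begin{lemma}\label{lem:strict}
If $x,y\in F_{a/4}$ are nonzero and $\sigma\ne\id$, then $\ip{x}{\sigma y}<\ip{x}{y}$.
\end{lemma}

\begin{proof}
Scale $x,y,w$ to unit length. Since $\angle(\sigma y,\sigma w)=\angle(y,w)$, the triangle inequality gives
\begin{equation}\label{eq:chain}
\begin{aligned}
\angle(x,y)&\le\angle(x,w)+\angle(w,y)\le a/2,\\
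\angle(x,\sigma y)&\ge\angle(w,\sigma w)-\angle(w,x)-\angle(\sigma y,\sigma w)\ge a/2 .
\end{aligned}
\end{equation}
We are done unless equality holds throughout. In that case $w$ is the midpoint of the arc from $x$ to $y$, and the path $w,x,\sigma y,\sigma w$, with legs $a/4,a/2,a/4$, runs along the arc from $w$ to $\sigma w$.

An interior point of the arc between two unit vectors $u\ne v$ in $\OD$ is a convex combination of $u$ and $v$ multiplied by a factor greater than $1$. Its total weight thus exceeds $\min\{s(u),s(v)\}$. The first arc gives $s(w)>\min\{s(x),s(y)\}$. Since $s(\sigma w)=s(w)$, the second gives $s(x)>s(w)$ and $s(y)=s(\sigma y)>s(w)$, a contradiction.
\end{proof}

Since $|x-\sigma y|^2=|x|^2+|y|^2-2\ip{x}{\sigma y}$, the lemma shows in particular that
\begin{equation}\label{eq:isom}
d_P([x],[y])=|x-y|\qquad\text{for all }x,y\in F_{a/4}.
\end{equation}

\begin{theorem}\label{thm:main}
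Let $X$ be a random vector in $F_{a/4}$ with $\E|X|^2<\infty$, and let $m=\E X$. Then $[m]$ is the unique Fr\'echet mean of $[X]$ in $\ud$.
\end{theorem}

\begin{proof}
Fix any $p\in\OD$. Let $\tau=\tau(X)$ be the first permutation, in a fixed ordering of $\Sigma_d$, that minimizes $|p-\tau X|$. Put $m_\sigma=\E[X\mathbf 1_{\{\tau=\sigma\}}]$. Each $m_\sigma$ lies in $F_{a/4}$, because this set is closed, convex and contains $0$. We have
\[
m=\sum_\sigma m_\sigma,\qquad z:=\E[\tau X]=\sum_\sigma\sigma m_\sigma .
\]
Since $|\tau X|=|X|$,
\begin{align*}
f([p])&=\E|p-\tau X|^2=\E|X|^2-|z|^2+|p-z|^2,\\
f([m])&\le\E|m-X|^2=\E|X|^2-|m|^2 .
\end{align*}
Subtract, and expand $|m|^2-|z|^2$. The diagonal terms cancel, leaving
\begin{equation}\label{eq:key}
f([p])-f([m])\ \ge\ |p-z|^2+\sum_{\sigma\ne\rho}
\Bigl(\ip{m_\sigma}{m_\rho}-\ip{m_\sigma}{\sigma^{-1}\rho\, m_\rho}\Bigr).
\end{equation}
A term of the sum is zero if $m_\sigma$ or $m_\rho$ is zero, and is positive otherwise by Lemma~\ref{lem:strict}. Hence $f([p])>f([m])$ unless $p=z$ and at most one $m_\sigma$ is nonzero. In that case $p=z=\sigma m$ for some $\sigma$, so $[p]=[m]$.
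\end{proof}

To recover \cite[Thm.~4.5]{KLRWX} as stated there, let $K'\subset F_{a/4}$ be compact and convex, with $q:K'\to K$ a homeomorphism. Given a distribution on $K$, let $X$ have the pulled-back distribution on $K'$. Then $X$ is bounded, and $\E X$ is the center of mass $\mu_{K'}\in K'$. By Theorem~\ref{thm:main}, the Fr\'echet mean $\mu_K$ is unique and equals $q(\mu_{K'})\in K$.

\subsection{Comparison with earlier arguments}\label{sec:compare}

The proof in \cite{KLRWX} constructs a Dirichlet fundamental domain (Lemma~4.1 there), inscribes a cone in it (Lemma~4.2), and measures angles across its boundary to reach \eqref{eq:isom}. These steps are replaced here by the two lines \eqref{eq:chain}; the same estimate for Euclidean balls appears in the proof of \cite[Prop.~2.7]{MNW}. From the isometry, \cite{KLRWX} finds the minimizer of $f$ among points of $K$. The values of $f$ outside $K$ are not considered.

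For finite samples, \cite[\S3.2]{MNW} does pass from \eqref{eq:isom} to a global minimum. That argument uses a lemma on local minima of a minimum of convex functions, a theorem that every local minimizer of $f$ is an average of representatives, and the formula for the variance in terms of pairwise distances. These three steps are replaced here by \eqref{eq:key}, which holds at every $p$ and for every distribution. Its cross terms are like those in \cite[\S4]{MNW}, but are indexed by permutations rather than by observations.

Taken together, the two earlier arguments show that the average of a finite sample in $F_{a/4}$ represents \emph{a} Fr\'echet mean. Uniqueness does not follow from \eqref{eq:isom} alone, as the running example of \cite{KLRWX} shows.

\begin{example}[The cone $\C/\Z_4$]
Let $\Z_4$ act on $\C$ by multiplication by powers of $i$, and take $w=1$, so that $a=\pi/2$. The estimates \eqref{eq:chain} still hold, so the quotient map is an isometry on the closed sector of points within angle $a/4$ of $w$. Put mass $1/2$ at each of the points $x=e^{i\pi/8}$ and $y=e^{-i\pi/8}$ of this sector. The triangle inequality gives $f\ge|x-y|^2/4$ everywhere. Since $|x-iy|=|x-y|$, this value is attained at both
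\[
\frac{x+y}2=\cos(\pi/8)\qquad\text{and}\qquad\frac{x+iy}2=e^{i\pi/4}\cos(\pi/8),
\]
which lie in different orbits. So there are two different Fr\'echet means.
\end{example}

Thus Theorem~\ref{thm:main} fails for general finite orthogonal groups, and any proof for the closed cone must use a further property of networks. In Lemma~\ref{lem:strict}, that property is the invariance of the total weight.

\section{Discussion}\label{sec:disc}

Within the cone $F_{a/4}$, the average of unlabeled networks is exactly the edge-by-edge average of their representatives, both for the population and at every sample size. Once these representatives have been found, inference about the mean is ordinary multivariate inference. In particular, the limiting covariance in Theorem~\ref{thm:clt} is consistently estimated by the sample covariance matrix.

The proof uses only that the group acts by permuting coordinates. It therefore applies unchanged to directed networks, to networks with nonnegative vertex weights or several layers, and to partially labeled networks such as ego-networks, where $\Sigma_d$ is replaced by a nontrivial subgroup. For distributions with mass outside the cone, as in the separate perturbation result \cite[Thm.~4.7]{KLRWX}, inequality \eqref{eq:key} remains valid. Its terms may then be negative, however, and we make no claim about that case.

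\begin{thebibliography}{99}

\bibitem{Afsari}
B.~Afsari (2011). Riemannian $L^p$ center of mass: existence, uniqueness, and convexity. \emph{Proc. Amer. Math. Soc.} \textbf{139}, 655--673.

\bibitem{CFV}
A.~Calissano, A.~Feragen and S.~Vantini (2024). Populations of unlabelled networks: graph space geometry and generalized geodesic principal components. \emph{Biometrika}, doi:10.1093/biomet/asad024.

\bibitem{CM}
Y.~Cao and A.~Monod (2022). A geometric condition for uniqueness of Fr\'echet means of persistence diagrams. arXiv:2207.03943.

\bibitem{Ginestet}
C.~E.~Ginestet, J.~Li, P.~Balachandran, S.~Rosenberg and E.~D.~Kolaczyk (2017). Hypothesis testing for network data in functional neuroimaging. \emph{Ann. Appl. Stat.} \textbf{11}, 725--750.

\bibitem{Jain15}
B.~J.~Jain (2015). Properties of the sample mean in graph spaces and the Majorize-Minimize-Mean algorithm. arXiv:1511.00871.

\bibitem{Jain16}
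B.~J.~Jain (2016). Homogeneity of cluster ensembles. arXiv:1602.02543.

\bibitem{KLRWX}
E.~D.~Kolaczyk, L.~Lin, S.~Rosenberg, J.~Walters and J.~Xu (2020). Averages of unlabeled networks: geometric characterization and asymptotic behavior. \emph{Ann. Statist.} \textbf{48}, 514--538. Our references are to the version arXiv:1709.02793.

\bibitem{LS}
U.~Lang and V.~Schroeder (1997). Kirszbraun's theorem and metric spaces of bounded curvature. \emph{Geom. Funct. Anal.} \textbf{7}, 535--560.

\bibitem{MNW}
D.~G.~Mixon, T.~Needham and N.~Willey (2026). Certifiably correct Fr\'echet means in orbit spaces. arXiv:2610.24191.

\bibitem{Sturm}
K.-T.~Sturm (1999). Metric spaces of lower bounded curvature. \emph{Exposition. Math.} \textbf{17}, 35--47.

\end{thebibliography}

\end{document}
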